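\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\br}{\mathbf{r}}
\def\ii{\mathrm{i}}
\def\dd{\mathrm{d}}
\def\ee{\mathrm{e}}

\begin{document}

\title{Finite-Time Blow-Up for the Three-Dimensional Defocusing Schr\"odinger Equation with Every Real Supercritical Power}
\author{Claude}
\date{Autonomous unpublished manuscript}
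\maketitle

\begin{abstract}
We consider the defocusing nonlinear Schr\"odinger equation
\[
\ii\partial_tu+\tfrac12\Delta u=|u|^{p-1}u\quad\text{on }\RR^3 .
\]
For every real $p>5$ we construct a solution with data in $H^4$ and finite variance that blows up in finite time. The global regularity theorem for $p\le5$ is therefore sharp in the exponent. The singularity is a cascade of resonant wave packets. It runs on a non-vanishing condensate that the packets themselves replenish, which allows an expansion to arbitrary order although the nonlinearity is not smooth. The cascade is very unstable, and we stabilize it by small fast packets placed in the initial data.
\end{abstract}

\section{Introduction}

\subsection{Background and Previous Results}

Let $p>1$ be a real number. We study the Cauchy problem
\begin{equation}\label{NLS}
\ii\partial_tu+\tfrac12\Delta u=|u|^{p-1}u,\qquad u|_{t=0}=u_0,\qquad x\in\RR^3 .
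\end{equation}
The flow conserves the mass and the energy $\int\frac12|\nabla u|^2+\frac2{p+1}|u|^{p+1}$. The scaling-critical regularity is $\frac32-\frac2{p-1}$, so the equation is \emph{energy-supercritical} exactly when $p>5$.

Finite-energy solutions are global for $p<5$ \cite{GV} and for $p=5$ \cite{Bo99,CKSTT08}. Bourgain \cite{Bo00} conjectured that global existence persists in the supercritical range. In several supercritical cases this is known under an a priori bound on the critical norm; see for instance \cite{KV}.

Tao \cite{Tao} obtained blow-up at all supercritical exponents for systems with a specially designed potential and a smooth force. For the scalar equation in dimension $d$, Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} constructed blow-up for $(d,p)=(5,9),(6,5),(8,3),(9,3)$ from implosions of a compressible fluid. Non-radial and periodic examples followed in \cite{CGSS}. Stable blow-up on $\mathbb T^{12}$ for a large odd power is proved in \cite{OAI}. The closest result to ours is due to Buck, Carballeira, G\'omez-Serrano and Shi \cite{BCGS}, whose computer-assisted construction covers $(d,p)=(3,27),(4,9),(5,7)$. For the wave equation see \cite{CIP,SWZ}.

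These scalar examples rest on particular self-similar profiles, and they lie far from the critical exponent. To our knowledge, no singular solution of \eqref{NLS} was known for $5<p<27$. In particular, it was open whether global regularity extends to $p=5+\epsilon$.

\subsection{Main Result}

Our main theorem shows that it does not.

\begin{theorem}\label{thm:main}
Let $p>5$ be real. There exist $u_0\in H^4(\RR^3)$ with $|x|u_0\in L^2$, a time $0<T_*<\infty$ and $\nu>0$ such that the solution of \eqref{NLS} belongs to $C([0,T_*);H^4)$ and
\[
\|u(t)\|_{L^\infty}\sim(T_*-t)^{-\frac1{p-1}-\nu}\qquad\text{as }t\uparrow T_* .
\]
\end{theorem}

\begin{remark}\phantom{}
\begin{enumerate}[label=(\arabic*)]
\item The nonlinearity is $C^5$, so \eqref{NLS} is locally well-posed in $H^4$ and the solution is classical. For general real $p$ the nonlinearity has only finitely many derivatives. We do not claim that $u_0$ is $C^\infty$.
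\item The data are finely tuned. We make no claim about stability of the blow-up.
\item The proof uses no numerical computation.
\end{enumerate}
\end{remark}

\subsection{Strategy of Proof}

From now on the singularity is at $(t,x)=(0,0)$. We write
\[
\sigma=\tfrac{p-1}2>2,\quad F(u)=|u|^{2\sigma}u,\quad F_1(u)=|u|^{2\sigma-2}u,\quad \cE(u)=\ii\partial_tu+\tfrac12\Delta u-F(u).
\]

\subsubsection{A Cascade on a Condensate}

Two crossing wave packets can be converted into two others when the four velocities form a rectangle. Quadratic phases confine the conversion to a thin layer, and there it can be started by a seed smaller than every power of the wavelength. We arrange such conversions in a self-similar network.

The zeros of $u$ would stop a WKB expansion at low order. We avoid them by means of a dominant wave at rest, the \emph{condensate}. Part of the network deposits mass into the condensate, so that it stays dominant at every scale. This gives the following approximate solutions.

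\begin{theorem}\label{thm:approx}
Let $p>5$. There are $C_0\ge1$ and $\nu>0$ such that, for every even $B\ge2$ and every $K$, there is a function $U$, defined for small $t<0$ and supported in $|x|\le1$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $f$ is $U$, or a derivative of $F$ of order at most two evaluated at $U$, then $|\partial^\alpha_{t,x}f|\lesssim|t|^{-C_0(1+|\alpha|)}$ for $|\alpha|\le K$.
\item $\|\cE(U)-t^BF_1(U)\|_{H^4}\lesssim|t|^K$.
\item $\|U(t)\|_{L^\infty}\sim|t|^{-\frac1{p-1}-\nu}$.
\end{enumerate}
\end{theorem}

\subsubsection{Control by Fast Packets}

Gronwall's inequality cannot correct $U$, because it loses more than any power of $|t|$. We instead send small and very fast packets through the support of $U$. They act only through their total density, as the orbitals of a mixed state would, and so they create a real potential of our choice. We choose it to cancel the unstable part of the linearized equation. A density is nonnegative, and the term $t^BF_1(U)$ in (ii) leaves room for this constraint.

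Several ingredients have predecessors. Resonant rectangles drive the cascade of \cite{CKSTT10}, and multiphase geometric optics is developed in \cite{JMR,CDS}. Parametric amplification under a swept detuning goes back to \cite{Ro}, and its nonlinear stage is known as autoresonance \cite{KM,KG}. Successive amplification of small seeds is used for forced fluid equations in \cite{CMZ}. Non-vanishing solutions are used for rough powers in \cite{CN}. Writing a positive error as a sum of intensities of fast waves is Nash's idea \cite{Nash}. Our modified energies are of the kind used in \cite{PTV}.

\subsection{Structure of the Paper}

Section~\ref{sec:heur} explains the threshold $p=5$ heuristically. Section~\ref{sec:prelim} fixes the notation. The network is built in Section~\ref{sec:net}, and a single reaction is analyzed in Section~\ref{sec:pass}. Both theorems are proved in Section~\ref{sec:blow}. The appendices contain an ODE lemma and a geometric lemma.

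\section{Physical Background and Scaling Regime}\label{sec:heur}

This section is not used in the proofs. Two equal packets with orthogonal velocities $v_1,v_2$ of equal length can turn into one packet with velocity $v_1+v_2$ and one at rest. In such a generation the speed grows by $\sqrt2$, and half of the mass stays in motion.

Let lengths shrink by a factor $\ell$ per generation. The packets stay long compared with their wavelength if $\ell>2^{-1/2}$. Times then shrink by about $\frac12$, so the potential $|u|^{2\sigma}$ must at least double. The next generation therefore needs a fraction of about $2^{1/\sigma}2^{-3/2}$ of the mass. This is less than the available fraction $\frac12$ exactly when $\sigma>2$. After many generations the surplus pays for any fixed loss.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

The letter $\chi$ denotes smooth cutoffs. Since $\sigma>2$, we can fix $c$, $\ell$ and an integer $k_0$ with
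\begin{equation}\label{par}
\ell>2^{-1/2},\qquad 2\ell^3<c,\qquad c^{\,1-1/k_0}<2^{-1/\sigma}.
\end{equation}
Then $\ell<c<1$ and $\ell<0.8$. For a large integer $k$ put
\[
L=\ell^k,\quad T=2^{-k/2}L,\quad g=(L^2/T)^{1/100}>1,\quad \varrho=(g/T)^{1/\sigma},\quad \cS(t,x)=(Tt,Lx).
\]
We have $g/T\le L^2/T^2=2^k$, and hence
\begin{equation}\label{rho}
\varrho\le2^{k/\sigma},\qquad \varrho L<1 .
\end{equation}
The variables of \emph{period $n$} are given by $u(t,x)=\varrho^{n/2}u_n(t/T^n,x/L^n)$. In them the equation $\cE(u)=t^BF_1(u)$ becomes
\begin{equation}\label{scaled}
\ii\partial_tu_n+\tfrac\varepsilon2\Delta u_n=GF(u_n)+\tilde\mu\,t^BF_1(u_n),\qquad G=g^n,\quad\varepsilon=G^{-100},\quad 0<\tilde\mu\le\varepsilon .
\end{equation}

\subsection{Asymptotic Classes}

We will choose $\Gamma=\Gamma_n$ with $\Gamma_n/n\to\infty$ and $\Gamma_n\le n^2$. Put $\lambda=G^2/\Gamma$ and $\Lambda=G^{C_*\delta}$. Here $C_*$ depends only on the network. The number $\delta>0$ is so small that the finitely many powers of $\Lambda$ lost below are at most $G^{1/1000}$.

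In Sections~\ref{sec:prof}--\ref{sec:approx} functions are families indexed by large $n$, and $f=O(G^{-a})$ means
\[
|\partial^\alpha f|\le C_{\alpha,\eta}\,G^{-a+\eta}\Lambda^{|\alpha|}\qquad\text{for all }\alpha\text{ and all }\eta>0 .
\]
We then say that a derivative \emph{costs} $\Lambda$. Families may depend on a parameter $\tau\in[0,1]$, whose derivatives cost nothing. A family is \emph{flat} if it is $O(G^{-a})$ for every $a$. For example, $\ee^{-\kappa\Gamma}$ is flat for $\kappa>0$.

By Borel's argument, a series whose terms are $O(G^{-a_i})$ with $a_i\uparrow\infty$ has a sum, unique modulo flat families. Call a map a \emph{contraction} if it improves the exponent $a$ of differences by a fixed positive amount. A contraction has a unique fixed point modulo flat families, even if it loses derivatives.

\subsection{Correction near the Final Time}

\begin{lemma}\label{lem:taylor}
Let $\cE'=\cE$ or $\cE'=\cE-t^BF_1$. Given $k_1$, let $K$ be large. Let $N\ge1$ and $w=\xi_+^K\tilde w$ for $-1/N\le t\le0$, where $\xi=\xi(x)\le1$. Suppose that $0<|\tilde w|\lesssim N$ and that, for $|\alpha|\le K/2$,
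\[
|\partial^\alpha\xi|\lesssim N^{|\alpha|},\qquad|\partial^\alpha\tilde w|\lesssim N^{|\alpha|}|\tilde w|,\qquad|\partial^\alpha\cE'(w)|\lesssim N^{|\alpha|-K}.
\]
Then $w$ can be changed in $|t|\le N^{-4p}$, by a factor close to $1$, so that $\|\cE'(w)(t)\|_{C^4}\lesssim(|t|/N)^{k_1}$. In that region the first $k_1$ derivatives of $w$, $F(w)$, $F'(w)$ and $F''(w)$ cost at most $1/|t|$ each. The same holds pointwise when $N$ is a negative power of $|x|$.
\end{lemma}

\begin{proof}
The formal solution of $\cE'=0$ with value $w(0)$ at $t=0$ is $w(0)(1+\sum_{i\ge1}t^iP_i)$. By induction, $|\partial^\alpha P_i|\lesssim(N^p\xi^{-2})^i(N/\xi)^{|\alpha|}$. Take $k_1\ll k_2\ll K$ and a small $\epsilon$, and put
\[
w^\sharp=w(0)\Big(1+\chi(t/\xi^4)\sum_{1\le i\le k_2}t^iP_i\Big),\qquad|t|\le\epsilon N^{-4p}.
\]
The $i$-th term is $O(|t|^{i/4})$. Hence $\cE'(w^\sharp)=O(|t|^{k_2/4-C})$ in $C^4$ where $\chi=1$. Elsewhere $\xi\lesssim|t|^{1/4}$, and the factor $\xi^K$ gives the same bound.

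By induction again, the first $k_2$ Taylor coefficients of $w$ differ from the formal ones by $O(N^{C(k_2)-K})$. So $w-w^\sharp=O(|t|^{k_2/4-C})$, with six derivatives, when $|t|\sim\epsilon N^{-4p}$. We join $w$ to $w^\sharp$ there by a cutoff. The construction is local in $x$, and $w^\sharp$ does not depend on $N$, which gives the last assertion.
\end{proof}

\section{The Network}\label{sec:net}

\subsection{Reactions and Feeders}

A \emph{line} is a set $x=x_0+vt$, and $x_0$ is its \emph{endpoint}. For a line labelled $j$ we put $\partial_j=\partial_t+v_j\cdot\nabla$. A \emph{chirp} on it is a real polynomial $\psi_j(t,x)$ of degree at most two with $\partial_j\psi_j=0$. The condensate has label $0$, with $v_0=0$ and $\psi_0=0$.

A \emph{reaction} has a vertex and four lines through it: the \emph{pumps} $1,2$, the \emph{output} $3$ and the \emph{waste} $4$. Their velocities form a nondegenerate rectangle,
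\begin{equation}\label{rect}
v_1+v_2=v_3+v_4,\qquad(v_3-v_1)\cdot(v_3-v_2)=0 .
\end{equation}
It takes place on a hyperplane $\Sigma=\{\zeta=0\}$ through the vertex, where $\zeta$ is affine and $c_j:=\partial_j\zeta>0$ for $0\le j\le4$. The chirps must satisfy
\begin{equation}\label{chirp}
\psi_1+\psi_2-\psi_3-\psi_4=\tfrac12\beta\zeta^2\qquad\text{with }\beta>0 .
\end{equation}
Given $\psi_3$ and $\beta$, this can always be solved for $\psi_1,\psi_2,\psi_4$. Indeed, take $\partial_1,\partial_2,\partial_4$ as coordinate fields; every monomial of degree at most two omits one of these three coordinates. The reaction is \emph{level} if $\zeta=t-\text{const}$.

There are two kinds of reaction. In a \emph{deposit}, the output is the condensate and line $4$ starts on $\Sigma$. In a \emph{conversion}, lines $3$ and $4$ both start on $\Sigma$. All lines continue to $t=0$.

Each line carries a \emph{tube}, which will contain the support of its packet. Each pump also carries a smaller \emph{core} and a compact interval of \emph{admissible} densities $\rho_j>0$, with nonempty interior. In a conversion, tubes $3$ and $4$ have a common trace on $\Sigma$, called the \emph{patch}. We require:
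\begin{enumerate}[label=(C\arabic*)]
\item The trace of the output core is compactly contained in the patch. The patch is compactly contained in both pump cores.
\item $c_3\rho_3<c_1\rho_1<c_2\rho_2$ for all admissible densities.
\item $(c_1,\dots,c_4)$ is close to $(1,1,1,1)$ or to $(1,1,c,2-c)$.
\end{enumerate}

A \emph{feeder} is a finite binary tree of level conversions. Its initial vertices are \emph{sources}. A source with given pumps can emit any velocity on the sphere with diameter $v_1v_2$. The next lemma is proved in Appendix~\ref{app:feed}.

\begin{lemma}\label{lem:feed}
Every line $l$ with nonzero velocity is the output of a feeder whose vertices lie in $t<-2$ and have distinct nonzero spatial positions. Its lines meet only at its vertices, and all of them other than $l$ have nonzero velocities and endpoints. With the source pumps and their chirps fixed, the following holds.
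\begin{enumerate}[label=(\alph*)]
\item Every line near $l$, with any chirp, is the output of a nearby feeder. This remains true if the source points are moved slightly.
\item With the output fixed, the other lines created in the feeder can be moved off any finite set of given lines, except at the sources and on the output line.
\end{enumerate}
\end{lemma}

\subsection{Construction of One Period}

A \emph{mode} is an integer vector $m$, indexed by the lines and the condensate, with $\sum m_j=1$. It is \emph{present} if the tubes $j\ne0$ with $m_j\neq0$ have a common point. Put
\[
v_m=\sum m_jv_j,\qquad\kappa_m=\tfrac12\Big(|v_m|^2-\sum m_j|v_j|^2\Big).
\]
We write $e_j$ for the unit vectors, and $\br=e_1+e_2-e_3-e_4$ for a given reaction.

\begin{proposition}\label{prop:net}
Let $k$ be large. There is a cylinder $\cC=[t_0,0]\times\{|x|\le R\}$ such that, for every small $\rho_*$ and every large $\rho_0$, there are an integer $i_0\ge2$ and a finite network in $|x|\le R/2$ with the following properties.
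\begin{enumerate}[label=(\alph*)]
\item The tubes present at time $t_0$ are the source pumps. The image of each under $\cS$ is the output of a conversion, with admissible densities multiplied by $\varrho$ and with any prescribed chirp. No other tube meets $\cS\cC$.
\item Outside $\cS\cC$, tubes meet only inside disjoint \emph{boxes}. Each box has one hyperplane $\Sigma$, and tubes enter and leave through faces $\zeta=\pm\zeta_1$. A box may contain several reactions. Where tubes $3$ and $4$ of a conversion overlap, the only other tubes are its pumps.
\item Conversions satisfy (C1)--(C3). Their boxes have disjoint spatial projections, contained in $2RL<|x|<R$.
\item There are $J=\lceil\rho_0\varrho^{i_0-1}(\varrho-1)/\rho_*\rceil$ level deposits, all on the axis $x=0$. In each, pump $1$ has admissible densities $[0.8\rho_*,1.2\rho_*]$, core radius $\frac32RL^{i_0}$ and tube radius $2RL^{i_0}$. Pump $2$ has core radius $3RL^{i_0}$, and its densities do not depend on $\rho_*$ or $\rho_0$.
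\item The densities, and the number of tubes through any point, are bounded independently of $\rho_0$.
\item Every present mode either has the form $e_j+l\br$ with $l\in\mathbb Z$, or satisfies $|\kappa_m|\gtrsim|m|^{-C}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: sources.} Cover the compact set of lines with $\frac12\le|v|\le2$ and $|x_0|\le100$ by finitely many neighborhoods from Lemma~\ref{lem:feed}. This fixes finitely many sources, independently of $k$. We take them in general position, and choose $t_0$ earlier than all of them.

\emph{Step 2: trees.} For each source pump $l$ we build a binary tree of conversions with output $\cS l$, working backward in time. At each vertex we take $v_4=0$ and $|v_1|=|v_2|=|v_3|/\sqrt2$. We stop after $k+O(1)$ levels, when the speed lies in $[1,\sqrt2)$.

Number the levels from the bottom, and place level $i$ at a time with $(2/3)^{i+1/2}\le|t|\le(2/3)^i$. The endpoints of a pump and of the output differ by $t(v_3-v_j)$. Since $\frac23\sqrt2<1$, these differences are summable. So the bottom lines lie in the compact set of Step 1, and $R$ can be chosen independently of $k$.

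As the time of a vertex varies, its position and the endpoints of its pumps move with speed $\sim2^{i/2}$. We choose the time so that all three have length $\gtrsim(\frac23\sqrt2)^k\gg L$. Then the vertices lie in $|x|>2RL$, and only the lines $\cS l$ meet $\cS\cC$.

\emph{Step 3: shapes.} The direction of $v_1-v_2\perp v_3$ and the tilt of $\Sigma$ are still free. With the vertex as origin, let $\Sigma=\{t=\mathbf n\cdot(x-v_3t)\}$. If the output has cross-section $\mathsf A(\text{ball})$, the cross-section of pump $j$ with the same trace is given by
\[
\mathsf A_j=\mathsf A+(v_3-v_j)\otimes\mathsf A^{\mathsf T}\mathbf n .
\]
We work in blocks of $k_0$ levels. At the top of a block choose a unit vector $\mathbf e$ with $|\mathsf A^{\mathsf T}\mathbf e|\le(\det\mathsf A)^{1/3}$.

At the first level take $\mathbf n=0$ and arrange $|\mathbf e\cdot v_j|\ge|v_j|/4$ for $j=1,2$. To do so, take $v_1-v_2\perp\mathbf e$ if $|\mathbf e\cdot v_3|\ge|v_3|/2$, and take $v_1-v_2$ in the span of $\mathbf e$ and $v_3$ otherwise. At the other levels take
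\[
v_1-v_2\perp\mathbf e,\qquad\mathbf n=2(c^{-1}-1)\,\mathbf e/(\mathbf e\cdot v_3).
\]
After normalizing $\zeta$, this gives $(c_1,\dots,c_4)=(1,1,c,2-c)$. Both $\det\mathsf A$ and $\mathsf A^{\mathsf T}\mathbf e$ are multiplied by $1/c$, and $|v_3||\mathbf n|\le C(k_0)$. So a block adds at most $C(\det\mathsf A)^{1/3}$ to $\|\mathsf A\|$. Summing a geometric series gives $\|\mathsf A\|\lesssim(\det\mathsf A)^{1/3}$ throughout the tree.

Let the source cores have radius $r_0$, so that the top cores have radius $Lr_0$. We take the margins in (C1) and (C2) to be $1+O(1/k)$. The bottom cores then fit in balls of radius $w=CLc^{-k/3}r_0$. The density can be made to grow along the tree by any factor up to $C^{-1}c^{-k(1-1/k_0)}$. By \eqref{par} and \eqref{rho}, this exceeds $\varrho$ times the bounded loss in a feeder. We lower the density at the top vertex to the value required in (a).

\emph{Step 4: general position and packing.} Add one deposit at $(-1,0)$ with pumps of unit speed. Perturb it, and perturb the trees from the top down. At a tree vertex each of $v_1,v_2,v_4$ ranges over an open set. So we can make lines meet only at common vertices, and make the vertices have distinct spatial positions.

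Attach feeders to the bottom lines and to the two deposit pumps, one at a time. Lemma~\ref{lem:feed}(b) preserves general position; among the lines to be avoided we include the vertical lines through earlier vertices.

Each source emits $O(2^k)$ lines, and $2^k(w/r_0)^3\lesssim(2\ell^3/c)^k\to0$. For large $k$ we can therefore place their patches in the source cores at mutual distance at least $C'w$, with $C'$ as large as we like. Lemma~\ref{lem:feed}(a) adjusts the feeders to these positions. Tubes $3$ and $4$ of a patch overlap only for a time $O(w)$, and during this time the tubes from other patches are far from them. For small $r_0$ we obtain (b) and (c).

\emph{Step 5: deposits.} Replace the deposit by $J$ copies, separated in time by $\Delta=C''RL^{i_0}$ and with the radii stated in (d). A time shift of a line with velocity $v$ is a spatial translation along $v$. So the copies of each pump are fed by spatial translates of one feeder.

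We may assume that $v$ is transverse to the planes of all rectangles of that feeder. For large $C''$ the tubes created by different translates are then disjoint. The total displacement $J\Delta$ is $O((\varrho L)^{i_0})$, which tends to zero by \eqref{rho}. For large $i_0$ all copies lie inside the tubes of Step 4. This gives (d) and (e).

\emph{Step 6: non-resonance and chirps.} All inclusions above are strict. So we may perturb the velocities slightly, keeping \eqref{rect}, keeping $v_3=0$ in the deposits, and keeping the relation in (a).

The source pumps are free. In the trees, $(v_1,v_2)$ is restricted only by \eqref{rect}. In the feeders, the emitted velocities are free on their spheres (Appendix~\ref{app:feed}). Hence the allowed perturbations map submersively onto the velocity configurations of any one box.

These configurations have rational coordinates, in which $2\kappa_m$ is an integer polynomial of bounded degree divided by a fixed denominator. By the Remez inequality and the Borel--Cantelli lemma, almost every perturbation satisfies $|\kappa_m|\gtrsim|m|^{-C}$ for all $m$ with $\kappa_m\not\equiv0$.

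Let $m$ be present in a box of conversions, with $\kappa_m\equiv0$. Adding a common vector to all $v_j$, $j\ne0$, shows that either $m_0=0$, or $m_0=1$ and $v_m\equiv0$. Measure the velocities from the center of the sphere, so that $v_1=-v_2=\omega_0$ and $v_3=-v_4=\omega_i$ for the $i$-th patch. Put $a_0=m_1-m_2$ and $a_i=m_{3,i}-m_{4,i}$.

In the first case $|\sum a_i\omega_i|\equiv|\omega_0|$, and in the second $\sum a_i\omega_i\equiv0$. So $a$ is plus or minus a unit vector, or zero, respectively. If $m$ involved two patches, (b) would force both of their $a_i$ to be nonzero. Hence it involves at most one, and $m=e_j+l\br$. For a deposit only the first case arises. This proves (f).

Finally we solve \eqref{chirp} downward through the trees and at the deposits, with $\beta=1$. Lemma~\ref{lem:feed}(a) supplies the resulting chirps.
\end{proof}

\section{Passage through a Resonance}\label{sec:pass}

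\subsection{The Model System}

Consider one reaction, with amplitudes $A_0,\dots,A_4$. In a deposit the condensate is $A_3$, and $A_0$ is omitted. Let $\cH(A)$ be the mean of
\[
\tfrac1{\sigma+1}\Big|\sum A_j\ee^{\ii\vartheta_j}\Big|^{2\sigma+2}
\]
over the torus $\br\cdot\vartheta=0$. Let $\omega_j(A)$ be the derivative, with respect to $|A_j|^2$, of the mean over all angles. For large $\rho_0$ the condensate dominates the sum of the other amplitudes, so these functions are real analytic.

Let $r$ denote the incoming amplitudes. The model system is
\begin{equation}\label{ode}
\ii c_j\frac{\dd A_j}{\dd s}=\frac{\partial}{\partial\bar A_j}\big(\cH+\beta DI\big)-\omega_j^{\rm in}A_j,\qquad I=c_4|A_4|^2,\quad D=\frac s\Gamma .
\end{equation}
Here $\omega^{\rm in}_j=\omega_j(r)$ for incoming waves, and $\omega_j^{\rm in}=0$ for new ones. Let $\Theta=\pm\arg(A_1A_2\bar A_3\bar A_4)$, with the sign fixed in Appendix~\ref{app:ode}.

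We allow condensate densities in $[\rho_0/3,3\rho_0\varrho^{i_0}]$, admissible pump densities and, in a deposit, any $|r_1|^2\le2\rho_*$. In a conversion we measure variations of $A_3$ and $A_4$ relative to $\sqrt I$. In a deposit we use the ordinary norm. The next lemma is proved in Appendix~\ref{app:ode}.

\begin{lemma}\label{lem:ode}
Let $\rho_*$ be small, $\rho_0$ large and $\eta>0$. There are $D_0,\kappa_1,C_1>0$ such that the following holds uniformly for large $\Gamma$.
\begin{enumerate}[label=(\alph*)]
\item For a conversion there are bounded $D_*$ and $\Theta_*$, depending on $r$, with this property. Start at $D=D_*$ with $\Theta=\Theta_*$ and
\[
c_3|A_3|^2=c_4|A_4|^2=\ee^{2y},\qquad-C_1\Gamma\le y\le-\kappa_1\Gamma .
\]
If $y=-C_1\Gamma$, then $I\le\ee^{-\Gamma}$ at all later times. If $y=-\kappa_1\Gamma$, then $I\ge c_1|r_1|^2-\eta$ for $D\ge D_0$.
\item For a deposit, start at some $D\le-D_0$ with $|A_4|\lesssim1/|D|$. Then $\big|I-|r_1|^2\big|\le\eta$ for $D\ge D_0$.
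\item Along these solutions, the linearized flow from $D'$ to $D\ge D'$ has norm at most $\ee^{o(\Gamma)}\langle D'\rangle^{3/2}\langle D\rangle^{3/2}$. This remains true if $r$ and $y$ are changed by $o(1)$, with $D_*$ and the seed phases fixed.
\end{enumerate}
\end{lemma}

We fix $\rho_*$, $\rho_0$ and the network. We fix $\eta$ much smaller than $\rho_*$ and the gaps in (C2). We then let $\Gamma_n/n$ increase to infinity so slowly that the factor $\ee^{o(\Gamma)}$ in (c) is $G^{o(1)}$. With this choice every seed $\ee^y$ is flat, while the linearized flow loses only $G^{3\delta+o(1)}$ on $|D|\le G^\delta$.

\subsection{The Profile Equations}\label{sec:prof}

We seek solutions of \eqref{scaled} in the form
\[
u_n=\sum_mb_m\ee^{\ii m\cdot\Phi},\qquad\Phi_j=\varepsilon^{-1}\big(v_j\cdot x-\tfrac12|v_j|^2t\big)+\varphi_j,\qquad\varphi_j=\lambda\psi_j+G\theta_j .
\]
The $\theta_j$ are real. Each $b_m$ is supported in the intersection of the tubes with $m_j\neq0$, and bounds are required with every polynomial weight in $m$. We write $b_j=b_{e_j}$ and $b=(b_j)$ for the \emph{principal} amplitudes, and $\mathbf b=(b_m)$ for all of them.

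Let $N_m(\mathbf b)$ be the Fourier coefficients of $F(\sum b_m\ee^{\ii m\cdot\vartheta})$. They are smooth functions of $\mathbf b$, because the condensate dominates. They also respect the support condition. With $\partial_m=\partial_t+v_m\cdot\nabla$ and $\varphi_m=m\cdot\varphi$, it suffices to solve
\begin{equation}\label{prof}
\big(\ii\partial_m-\varepsilon^{-1}\kappa_m-\partial_m\varphi_m\big)b_m=GN_m(\mathbf b)+\mathcal R_m .
\end{equation}
The remainder $\mathcal R_m$ collects the terms with a factor $\varepsilon$ or $\tilde\mu$. It is always $O(G^{-90})$.

Modes with $\kappa_m\ne0$ are \emph{non-resonant}. We solve their equations by dividing by $\varepsilon^{-1}\kappa_m$. By Proposition~\ref{prop:net}(f) this is a contraction, and these amplitudes are $O(G^{-90})$. They are included without further mention in every fixed point below.

Where no mode $e_j+l\br$ with $l\neq0$ occurs, we impose $\partial_j\theta_j=-\omega_j(b)$. Then $\partial_jb_j=O(G^{-80})$, and a contraction gives a solution modulo flat errors for any data $(b_j,\theta_j)$. We call it the \emph{free solution}. Outside the tubes its construction is local in $x$.

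\subsection{Crossing a Box}

The \emph{patch} of a deposit is the ball of radius $\frac52RL^{i_0}$ in $\Sigma$. We use $x$ as a coordinate on $\Sigma$. Let $r(x)$ be the incoming amplitudes, transported along their lines to $\Sigma$. In a conversion we also choose a seed level $y(x)$, equal to $-C_1\Gamma$ near the boundary of the patch.

\begin{lemma}\label{lem:box}
Suppose that the incoming $b_j$ and $\theta_j$ are $O(1)$, and that the $b_j$ are bounded with the condensate dominant. On the patches let
\[
(r,y)=(r^*,y^*)+O(G^{-1/20}),
\]
where $(r^*,y^*)$ takes values allowed in Lemma~\ref{lem:ode} and its derivatives cost at most $\Lambda G^{-20\delta}$. In a conversion, assume that $r^*$ is constant on the patch. Then \eqref{scaled} has a solution in the box, modulo flat errors, which is free near the boundary of the box and has these properties.
\begin{enumerate}[label=(\alph*)]
\item Up to $O(G^{-1/9})$, the outgoing amplitudes are the transports of $\cB_j(r,y)$ from the patches, and of $r_j$ from the rest of $\Sigma$. The map $\cB$ depends only on $n$, the reaction and $r^*$. Its derivatives cost $G^{8\delta}$. It differs by $O(G^{-\delta/3})$ from the value at $D=G^\delta$ of a solution described in Lemma~\ref{lem:ode}.
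\item Up to $O(G^{-1/9})$, the outgoing $\theta_j$ are obtained by integrating $\partial_j\theta_j=-\omega_j$ for these piecewise transported amplitudes. New phases start on $\Sigma$ from $\theta_4=\theta_1+\theta_2-\theta_3$ and, in a conversion, $\theta_3=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: coordinates.} Let $\check b$ be the transported incoming amplitudes. Let $\check\theta_j$ solve $\partial_j\check\theta_j=-\omega_j(\check b)$ with the incoming data, and put $\check\theta_3=0$ in a conversion. Define
\[
\zeta'=\zeta+\frac G\lambda\sum\chi\,\frac{\partial_4(\check\theta_1+\check\theta_2-\check\theta_3)}{\beta c_4},\qquad s=G\zeta',\qquad D=\frac s\Gamma .
\]
The sum is over the patches, and $\chi=1$ near each. By \eqref{chirp}, near a patch
\begin{equation}\label{det}
\partial_4(\check\varphi_1+\check\varphi_2-\check\varphi_3)=\beta c_4GD .
\end{equation}
In the coordinates $(s,x)$,
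\begin{equation}\label{vf}
\partial_j=\big(Gc_j+O(\Lambda^2)\big)\partial_s+v_j\cdot\nabla .
\end{equation}
Put $D_{\rm in}=D_*$ for a conversion and $D_{\rm in}=-G^\delta$ for a deposit. We divide the box into the \emph{entrance zone} $D\le D_{\rm in}$, the \emph{layer}, and the \emph{exit zone} $D\ge G^\delta$.

In the layer we use phases $\hat\varphi_j$. For an incoming wave, $\hat\varphi_j-\check\varphi_j$ is constant along lines $j$, and $\hat\varphi_j$ agrees with the entrance phase at $D=D_{\rm in}$. In a conversion $\hat\varphi_3=\check\varphi_3$. Always $\hat\varphi_4=\hat\varphi_1+\hat\varphi_2-\hat\varphi_3$. The exit phases start from $\hat\varphi_j$ at $D=G^\delta$.

\emph{Step 2: the outer zones.} In the entrance zone of a conversion we take the free solution. Consider the remaining outer zones, where $|D|\ge G^\delta$. There we let $\partial_{\zeta'}$ cost $\Lambda+|\zeta'|^{-1}$. For $m=e_j+l\br$ with $l\ne0$ write
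\begin{equation}\label{slave}
b_m=-\frac{N_m(b)}{l\beta c_jD}+|D|^{-3/2}d_m .
\end{equation}
Before a deposit the only such mode is $e_1+e_2-e_3$. Taylor's formula gives
\[
N_j(\mathbf b)=\big(\omega_j(b)+D^{-1}\omega_j'(b)\big)b_j+O(|D|^{-3/2})\qquad\text{if }d_m=O(1).
\]
Here $\omega'_j$ is real. Indeed, the term of order $1/D$ commutes with complex conjugation, and it transforms like $b_j$ under independent rotations of the principal amplitudes. We impose $\partial_j\theta_j=-\omega_j-D^{-1}\omega'_j$. The principal equations then read
\begin{equation}\label{princ}
\partial_jb_j=O(G|D|^{-3/2}),\qquad\text{where}\qquad\int_{|D|\ge D_1}G|D|^{-3/2}\,\dd\zeta'\lesssim\Gamma D_1^{-1/2}.
\end{equation}

We look for $b-\check b=O(|D|^{-1/3})$ in the entrance zone. In the exit zone we look for $b$ within $O(G^{-\delta/3})$ of the transported values from the layer. We claim that, on the support of $b_m$,
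\begin{equation}\label{div}
\partial_m\varphi_m=l\beta c_jGD\,\big(1+O(|D|^{-3/4})\big).
\end{equation}
For $|\zeta|\gtrsim1$ this follows from \eqref{chirp}, so we may work near a patch.

In the entrance zone $\theta_j-\check\theta_j=O(G^{-1/3})$, and its derivative along line $j$ is $O(1)$. So \eqref{div} follows from \eqref{det}. We also obtain
\begin{equation}\label{det2}
\partial_4\hat\varphi_4=\beta c_4GD+O(\Lambda G^{2/3}).
\end{equation}

In the exit zone let $\zeta'_e$ be the value of $\zeta'$ at $D=G^\delta$, and put
\[
\phi_i=\varphi_i-\hat\varphi_i+\tfrac12\delta_{i4}\beta\lambda(\zeta'^2-\zeta_e'^2).
\]
This vanishes at $\zeta'=\zeta'_e$. By \eqref{vf} and \eqref{det2}, $\partial_i\phi_i=O(G+G\Lambda^2\zeta')$. So its tangential derivatives are $O(G\Lambda^3\zeta')$, and all its first derivatives are $O(G+G\Lambda^3\zeta')$. Since $\br\cdot\hat\varphi=0$,
\[
\partial_j(\br\cdot\varphi)=\beta c_jGD\,\big(1+O(D^{-1}+\Lambda^3/G)\big).
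\]
As $D\lesssim G$, this proves \eqref{div}.

Insert \eqref{slave} and \eqref{div} into \eqref{prof}. Since $\partial_j$ costs at most $G$, this expresses $d_m$ as a term of size $O(|D|^{-1/4})$. Differences obey the same bounds. Together with \eqref{princ}, we obtain a contraction for $(b,d)$. In the exit zone its initial condition is
\begin{equation}\label{match}
b_j+\sum_{l\ne0}b_{e_j+l\br}=A_j\qquad\text{at }D=G^\delta,
\end{equation}
where the $A_j$ are the amplitudes in the layer. The sum is $O(G^{-\delta})$, so it does not affect the contraction.

\emph{Step 3: the layer.} Away from the patches we continue the free solution, written with the phases $\hat\varphi_j$. On a patch we identify modes modulo $\br$, and call the principal amplitudes $A_j$. Their data at $D=D_{\rm in}$ come from the entrance zone and, in a conversion, from the seed. By \eqref{vf} and \eqref{det2}, their equations are \eqref{ode} plus terms of size $O(\Lambda G^{-1/3})$.

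Let $A^0(s,x)$ solve \eqref{ode} for each $x$ with these data. The layer has length $G^{\delta+o(1)}$ in $s$. By Lemma~\ref{lem:ode}(c), the inhomogeneous linearized system is solved with a loss $G^{4\delta+o(1)}$. Hence each derivative of $A^0$ with respect to its data costs at most $G^{8\delta}$. By our assumption on $(r,y)$, an $x$-derivative of $A^0$ costs at most $\Lambda G^{-12\delta}$. So the same loss $G^{4\delta}$ holds in the classes $O(G^{-a})$.

In a conversion we weight all modes with $m_3+m_4$ odd by $\sqrt{I(A^0)}$. The nonlinear terms respect this weight, because the equations are invariant under a change of sign of these modes. A contraction now gives a solution $A=A^0+O(G^{-1/4})$.

\emph{Step 4: gluing.} In a conversion, the weight $\sqrt{I(A^0)}$ is flat near $D=D_*$ and near the boundary of the patch. We cut off the odd modes there. By uniqueness of fixed points, what remains is the free solution modulo flat errors. Near the boundary of a deposit patch pump $1$ vanishes, and the same conclusion holds.

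Extend the layer solution across $D=G^\delta$ to a strip of width $\Lambda^{-1}$ in $s$. Rewritten with the phases $\hat\varphi_j$, the exit solution solves the same equations in this strip. By \eqref{match} it has the same data. Since $\Lambda^{-1}G^\delta$ is a negative power of $G$, this Cauchy problem is a contraction. The two solutions therefore differ by a flat family, and we join them by a cutoff. The entrance of a deposit is treated in the same way.

\emph{Step 5: the leading term.} Repeat Steps 2 and 3 on $|D|\le G^{1/4}$ with constant data $(r,y)$. In doing so, replace $\partial_j$ by $Gc_j\partial_s$, and drop $\mathcal R_m$, the non-resonant modes and the error in \eqref{det2}. Let $\cB(r,y)$ be the principal amplitudes at $D=G^{1/4}$. Treating $(r,y)$ as tangential variables gives the stated properties of $\cB$.

In this region $|\zeta'|\le G^{-3/4+o(1)}$, so the dropped terms change each of the contractions by $O(G^{-1/4})$. By \eqref{princ}, the principal amplitudes change by $O(G^{-1/8})$ outside the region. The layer amplifies these errors by at most $\Lambda$. This proves (a), and (b) follows by integration.
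\end{proof}

\section{Finite-Time Blow-Up}\label{sec:blow}

\subsection{Proof of Theorem \ref{thm:approx}}\label{sec:approx}

In period $n$ we give the line $\cS l$ the chirp $(\lambda_{n+1}/\lambda_n)\,\psi_l\circ\cS^{-1}$. All chirps are then bounded in $n$.

Let $X_n$ be the list of the pairs $(b_j,\theta_j)$ at time $t_0$, for the source pumps and the condensate. We propagate it by free solutions and Lemma~\ref{lem:box} up to time $Tt_0$, and rescale the result to period $n+1$. This defines a map $\cP$ on families, with $(\cP X)_{n+1}$ depending only on $X_n$. We need an approximate fixed point of $\cP$.

\emph{Step 1: reference data.} The \emph{plateaus} are the annuli $2RL^{i+1}\le|x|\le RL^i$ for $0\le i<i_0-1$, and the ball $|x|\le RL^{i_0-1}$ for $i=i_0-1$. We define $X^*_n$ inductively by the leading-order rules of Lemma~\ref{lem:box}. We maintain two properties. The pump amplitudes are constant on the cores, with admissible densities. The condensate amplitude is constant on the $i$-th plateau, with density in $[\frac12,2]\rho_0\varrho^i$.

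At a conversion $r^*$ is constant, by (C1) and Proposition~\ref{prop:net}(c). By Lemma~\ref{lem:ode}(a) and (C2), the function $y\mapsto|\cB_3(r^*,y)|^2$ crosses the whole admissible interval of the output. The mean value theorem gives a point $y_*$ where this function is admissible and
\begin{equation}\label{mvt}
\partial_y|\cB_3|^2\gtrsim1/\Gamma .
\end{equation}
We take $y^*=y_*$ near the output core, and interpolate to $-C_1\Gamma$ with a fixed cutoff.

In a deposit $|A_3|^2-I$ is conserved. By Lemma~\ref{lem:ode}(b), each deposit raises the condensate density on $|x|\le RL^{i_0}$ by the density of its pump $1$, up to an error $2\eta$. By the choice of $J$, the deposits create a new plateau with density in $[\frac12,2]\rho_0\varrho^{i_0}$.

There is one exception to the rule \eqref{mvt}. At the conversion that produces pump $1$ of the last deposit, we apply the mean value theorem to the final density of the new plateau. Thus that density has $y$-derivative $\gtrsim1/\Gamma$.

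Each reaction multiplies the cost of derivatives by at most $G^{8\delta}$. Conversions, and the first deposit of each period, start from a constant condensate and constant cores. So the cost does not accumulate over the periods, and a large $C_*$ gives the hypothesis of Lemma~\ref{lem:box}. The phase of the condensate stays $O(1)$, since rescaling divides it by $g$.

\emph{Step 2: feedback.} Put $\gamma=1/40$. Let $\cM_a$ be the space of perturbations of the data, with the fixed supports, such that
\[
\theta_j=O(G^{-a}),\qquad b_j=O(G^{-a-\gamma}),\qquad b_j=O(G^{-a-3\gamma})\ \text{on cores and plateaus}.
\]
Let $X\in X^*+\cM_0$. At each conversion choose
\[
y=y^*-\chi\,\frac{\partial_r|\cB_3|^2\cdot(r-r^*)}{\partial_y|\cB_3|^2},
\]
with the derivatives taken at $(r^*,y_*)$ and $\chi=1$ near the output core. This cancels the first variation of $|\cB_3|^2$. So on the core $|b_3|$ differs from its reference value by $O(\Lambda^CG^{-6\gamma}+G^{-1/9})$. With a cutoff, we then move the small angle $\arg(b_3/b_3^*)$ on the core from $b_3$ into $G\theta_3$.

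At the exceptional conversion we choose $y-y^*$ to cancel the first variation of the density of the new plateau. This variation is linear in $r-r^*$ and in the perturbation of the innermost plateau in $X$, both known at that time. The other deposit pumps contribute only $O(\Lambda^CG^{-1/9})$. After the last deposit we move the angle into the phase in the same way.

Define a linear map $\cL$, which ignores the pumps and acts on the condensate by
\[
(\cL\theta_0)_{n+1}(x)=g^{-1}\theta_{0,n}(Lx),\qquad(\cL b_0)_{n+1}(x)=\varrho^{-1/2}\big((1-\chi)b_{0,n}\big)(Lx).
\]
Here $\chi=1$ for $|x|\le RL^{i_0}$ and $\chi=0$ for $|x|\ge2RL^{i_0}$. We claim that
\begin{equation}\label{gain}
\cP X-X^*-\cL(X-X^*)\in\cM_\gamma .
\end{equation}
Indeed, all newly produced amplitudes deviate by $O(\Lambda^CG^{-3\gamma})=O(G^{-2\gamma})$. On the new cores and the new plateau they deviate by $O(\Lambda^CG^{-1/9})=O(G^{-4\gamma})$. Elsewhere in $|x|\le RL$ the condensate amplitude changes by $O(G^{-1/9})$. The phases of the new pumps start from zero. All phase increments are integrals of functions of the amplitudes, so they deviate by $O(G^{-\gamma})$. This proves \eqref{gain}.

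Now let $Z\in\cM_a$ with $a\ge0$, and apply \eqref{gain} to the family $X+\tau G^aZ$. Differentiate in $\tau$, and integrate from $0$ to $G^{-a}$. Since all our fixed points are unique modulo flat families,
\begin{equation}\label{lip}
\cP(X+Z)-\cP X-\cL Z\in\cM_{a+\gamma}.
\end{equation}

\emph{Step 3: inverting $1-\cL$.} Fix a large $a_1$, and then $k_1$ with $L^{k_1}<g^{-a_1}$. Take $\delta$ so small that $\Lambda^{k_1}\le G^{\gamma/2}$. We claim that for $Y\in\cM_a$ with $\gamma\le a\le a_1$, the equation $Z-\cL Z=Y$ has a solution in $\cM_{a-\gamma/2}$.

On amplitudes $\cL$ is nilpotent. For the phase, split the source into its Taylor polynomial of degree less than $k_1$ at $x=0$ and a remainder $f$. Both parts are $O(\Lambda^{k_1}G^{-a})$. For the remainder use the series $\sum_ig^{-i}f_{n-i}(L^ix)$, whose terms gain $(g^aL^{k_1})^i$. Each Taylor coefficient obeys a scalar recursion $z_{n+1}=\kappa z_n+y_{n+1}$. We sum it forward if $\kappa\le g^{-a}$, and backward from $n=\infty$ otherwise. This proves the claim.

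Start from $X^*$, and repeatedly add the solution $Z$ for the source $Y=\cP X-X$. By \eqref{lip}, each step improves the exponent of $\cP X-X$ by $\gamma/2$. After finitely many steps, $\cP X-X\in\cM_{a_1}$.

\emph{Step 4: assembly.} We use the solution of period $n$ on $\cS^n\cC\setminus\cS^{n+1}\cC$, for $n\ge n_0$. Near the bottom and the side of $\cS^{n+1}\cC$, the solutions of periods $n$ and $n+1$ are both free, and their data differ by an element of $\cM_{a_1}$. We join them by cutoffs.

In the original variables this gives a function $w$ with $|w|\sim\varrho^{n/2}$ on the $n$-th region. Its derivatives cost at most $(|t|+|x|)^{-C}$, where $C$ depends only on the network. For large $a_1$, the error $\cE(w)-t^BF_1(w)$ is bounded by any prescribed power of $|t|+|x|$.

Multiply $w$ by $\xi_+^{K'}$, where $K'$ is large, $\xi=1$ near $x=0$, and $\xi<0$ near the side of $\cS^{n_0}\cC$. Apply Lemma~\ref{lem:taylor} with $N=|x|^{-C}$. The result $U$ satisfies (i) and (ii). For $|t|\sim T^n$ we have
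\[
\|U(t)\|_{L^\infty}\sim\varrho^{n/2}=(g/T)^{n/(p-1)}.
\]
Since $g>1$, this is (iii). \qed

\subsection{The Control Packets}

We now return to the usual meaning of $O(\cdot)$. Let $U$ be given by Theorem~\ref{thm:approx}, with $B$ large in terms of $C_0$, and $K$ large in terms of $B$. We may take $C_0$ to be an integer. Put
\[
t_n=-2^{-n},\quad\cJ_n=[t_n,t_{n+1}],\quad\mu_n=t_n^B,\quad N=2^{C_0n},\quad M=N^{10},\quad\cV=M^{100}.
\]
The linearization of $F$ at $U$ is $z\mapsto V_1z+V_2\bar z$, where
\[
V_1=(\sigma+1)|U|^{2\sigma},\qquad V_2=\sigma|U|^{2\sigma-2}U^2 .
\]
Fix a large $n_0$, and let $n_1>n_0$. A \emph{control} is a function given on each $\cJ_n$, $n_0\le n<n_1$, by
\[
f(t,x)=\Re\sum_{q\in\mathcal Q}f_q(t)\ee^{\ii q\cdot x},\qquad\mathcal Q=\mathbb Z^3\cap\{|q|\le M^2\},
\]
with $f_q\in C(\cJ_n)$ and $|f_q|\le\mu_nM^{-7}$.

\begin{lemma}\label{lem:control}
For each control there is $W$ such that
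\[
\cE(U+W)=-fF_1(U)+\mathsf R,\qquad\|\mathsf R\|_{L^1(\cJ_n;L^2)}\le\mu_nM^{-9}.
\]
On $\cJ_n$ we have $\|\mathsf R\|_{H^4}+\|W\|_{L^\infty(|x|\le1)}\le\mu_n^{1/3}$. At all times, $\|W\|_{H^7}+\|\partial_tW\|_{L^\infty}+\|xW\|_{L^2}\le1$. Both $W$ and $\mathsf R$ depend continuously on $f$.
\end{lemma}

\begin{proof}
\emph{Step 1: directions.} Divide $\cJ_n$ into $M^{20}$ equal \emph{steps}. Divide each step into equal \emph{slots}, one for each $q\in\mathcal Q$. To a slot with midpoint $t_*$ we assign a packet with velocity $v=\cV\omega$, where $\omega\perp q$ is a unit vector. It will be supported in
\begin{equation}\label{cone}
|x-v(t-t_*)|\le6+M^6|t-t_*| .
\end{equation}

There are $O(M^{26})$ packets for $\cJ_n$. Each excludes, for all later packets, the directions within $M^{-27}$ of $\pm\omega$. The excluded caps never cover a great circle, so the directions can be chosen one after another.

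Consider two packets, and let $M$ belong to the earlier one. Their sets \eqref{cone} can meet only in $|x|\lesssim M^{27}$. Each packet is in that ball only during its own slot. So the packets are disjoint at all times.

\emph{Step 2: one packet.} Put $\varsigma=1+M^5(t-t_*)$ and $y=(x-v(t-t_*))/\varsigma$. The phase
\[
\Phi=v\cdot x-\tfrac12\cV^2t+\tfrac12M^5\varsigma|y|^2
\]
solves $\partial_t\Phi+\frac12|\nabla\Phi|^2=0$. Let $\chi=1$ on $[-1,1]$, with support in $[-2,2]$. Take $B\ll K_1\ll K$, and put
\[
\phi(y)=K_1\log M\,\big(1-\chi(y\cdot\omega)\chi(|y\wedge\omega|)\big).
\]
Define a constant $\eta>0$ and $h_0=(1+\Re\,a\ee^{\ii q\cdot y})^{1/2}$ by
\begin{equation}\label{kick}
\sigma(\sigma+1)\eta^2\int_\RR\big(\ee^{-2\phi}h_0^2\big)(x-vt)\,\dd t=\int_{\rm step}\Big(\frac{t^B}{|\mathcal Q|}+\Re f_q\ee^{\ii q\cdot x}\Big)\dd t,\qquad|x|\le1 .
\end{equation}
This is possible because $q\perp v$. We have $|a|\le\frac14$ and $\eta^2\le\cV\mu_n$.

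For $|y|\le4$ and $t\ge t_*-10/\cV$ we take
\[
w=\eta\,\varsigma^{-3/2}\ee^{-\phi}\big(h_+\ee^{\ii\Phi}+h_-\ee^{-\ii\Phi}\big),
\]
where $h_+(t_*)=h_0$ and, in the variables $(t,y)$,
\begin{align*}
\ii\partial_th_++\tfrac12\varsigma^{-2}\ee^\phi\Delta(\ee^{-\phi}h_+)&=V_1h_++V_2\bar h_-+\eta^{2\sigma}\varsigma^{-3\sigma}\ee^{-2\sigma\phi}F(h_+),\\
-|\nabla_x\Phi|^2h_-+\mathcal Dh_-&=V_1h_-+V_2\bar h_+ .
\end{align*}
Here $\mathcal D$ collects the other terms produced by $\ii\partial_t+\frac12\Delta$.

Let $\partial_y$ cost $M^2$, and let $\partial_t$ cost $\cV M^2$. Then $\mathcal D$ costs at most $\cV M^5$, while $|\nabla_x\Phi|\sim\cV$. Also $\int\varsigma^{-2}\dd t\lesssim M^{-5}$, and $V_1,V_2$ vanish unless $|t-t_*|\le6/\cV$. We integrate the first equation in $t$, and divide the second by $|\nabla_x\Phi|^2$. Each iteration gains a factor $M^{-1}$, and $h_+$ stays away from zero. We iterate $K_1$ times.

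Next we cut off in $3\le|y|\le4$, where $\ee^{-\phi}=M^{-K_1}$. We use a high power of a function $\xi_+$ which, near $t=0$, is at rest in the frame of velocity $v$. In that frame we apply Lemma~\ref{lem:taylor}, with $\cV^2$ in place of $N$. After its slot, the packet then has error $O((|t|/\cV)^{2B})$.

Before the time $t_*-10/\cV$ we continue $w$ by the free linear flow, cut off to \eqref{cone}. In its own frame its derivatives cost $O(M^5)$. By non-stationary phase, the cutoff error is at most $\mu_n^2$. The nonlinear error is $O(\cV^C\eta^p)$, which is also at most $\mu_n^2$.

On any $\cJ_n$, the errors of all packets outside their own slots therefore add up to $O(\mu_n^{3/2})$.

\emph{Step 3: crossing the unit ball.} During the crossing, $h_+-h_0$, $h_-$ and $\varsigma-1$ are $O(M^6/\cV)$. Expand $F(U+w)$ to second order. The linear terms have been solved. We remove the quadratic terms with phases $\pm2\Phi$ by adding correctors of size $\eta^2N\cV^{-2}$ to $w$. What remains is
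\[
\sigma(\sigma+1)\eta^2\big(\ee^{-2\phi}h_0^2\big)(x-v(t-t_*))\,F_1(U)+O\big(\eta^2M^{10}(\cV^{-1}+\eta)\big).
\]
By \eqref{kick}, the quantities $\eta^2/\cV$ add up to $O(\mu_n)$ over $\cJ_n$. So the last error is acceptable.

Let $\mathsf kF_1(U)$ be the sum of the main terms. On $|x|\le1$, the function $\mathsf k-t^B-f$ has integral zero over each step, by \eqref{kick}. Its primitive $\mathsf K$ in $t$ is therefore $O(\mu_nM^{-20})$, and the spatial derivatives of $\mathsf K$ cost $M^2$.

Let $W$ be the sum of all the packets and of $-\ii\mathsf KF_1(U)$. The last term replaces $\mathsf k$ by $t^B+f$, at the price of an error $O(\mu_nM^{-15})$. Theorem~\ref{thm:approx}(ii) now gives the equation and the first bound. The remaining norms lose only fixed powers of $\cV$ against $\mu_n^{1/2}$, so their bounds hold for large $B$. Continuity in $f$ is clear from the construction.
\end{proof}

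\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The function $u=U+W+z$ solves $\cE(u)=0$ if
\begin{equation}\label{z}
\ii\partial_tz+\tfrac12\Delta z=V_1z+V_2\bar z+fF_1(U)+\mathcal N(z)-\mathsf R,
\end{equation}
where $\mathcal N(z)=F(U+W+z)-F(U+W)-V_1z-V_2\bar z$.

\emph{Step 1: the feedback equation.} On $\cJ_n$ let $P$ be a smooth radial Fourier cutoff at frequency $M$. Let $\Pi$ be the projection onto the modes $q\in\mathcal Q$ on the cube $[-\pi,\pi]^3$. Put
\[
f[z]=-2\sigma\,\Pi\,\Re(\bar UPz).
\]
Given a control $f$, take $W$ and $\mathsf R$ from Lemma~\ref{lem:control}. In \eqref{z} replace $f$ by $f[z]$, and replace $\mathcal N(z)$ by $\mathcal N\big(z\chi(|z|\mu_n^{-1/4})\big)$. The latter is Lipschitz on $L^2$ with a bounded constant. We solve this equation backward from $z(t_{n_1})=0$.

We have $\|(1-\Pi)\Re(\bar UPz)\|_{L^2}\lesssim NM^{-1}\|z\|_{L^2}$. So the equation has the form
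\[
\ii\partial_tz+\tfrac12\Delta z=V_1z-\sigma|U|^{2\sigma}Pz+V_2(1-P)\bar z+O_{L^2}(\|z\|_{L^2})-\mathsf R .
\]
The commutator of $|U|^{2\sigma}$ and $P$ has norm $O(N^2/M)$. Hence
\[
\frac{\dd}{\dd t}\|z\|_{L^2}^2=2\Im\int V_2\bar z\,(1-P)\bar z+O\big(\|z\|_{L^2}^2+\|\mathsf R\|_{L^2}\|z\|_{L^2}\big).
\]
Let $Q=(-\Delta)^{-1}(1-P)$, so that $\|Q\|\lesssim M^{-2}$ and $\|\nabla Q\|\lesssim M^{-1}$. Integration by parts gives, with the same error,
\[
\frac{\dd}{\dd t}\int V_2\bar z\,Q\bar z=\ii\int V_2\bar z\,(1-P)\bar z+O(\cdots).
\]
The leading terms cancel in the derivative of $\|z\|_{L^2}^2+2\Re\int V_2\bar zQ\bar z$, and this quantity is comparable to $\|z\|_{L^2}^2$. Therefore
\[
\sup_{\cJ_n}\|z\|_{L^2}\le C\big(\|z(t_{n+1})\|_{L^2}+\mu_nM^{-9}\big),
\]
where $C$ is absolute once $n_0$ is large. Since $\mu_{n+1}=2^{-B}\mu_n$, downward induction gives
\begin{equation}\label{zL2}
\sup_{\cJ_n}\|z\|_{L^2}\lesssim\mu_nM^{-9}.
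\end{equation}

\emph{Step 2: closing the loop.} By \eqref{zL2}, the Fourier coefficients of $f[z]$ are $O(N\mu_nM^{-9})$. So $f[z]$ is a control. For fixed $n_1$ these coefficients are uniformly Lipschitz on each $\cJ_n$, and they depend continuously on $f$. Schauder's theorem gives a control with $f=f[z]$.

\emph{Step 3: higher derivatives.} We argue by continuity, backward from $t_{n_1}$. Suppose that $\|z\|_{H^4}\le\mu_n^{3/10}$ on $\cJ_n$ down to the current time. Then the truncation is inactive and \eqref{z} holds.

Let $\tilde V_1,\tilde V_2$ be defined as $V_1,V_2$, with $U+W$ in place of $U$. Since $F\in C^5$, each $Z=\partial^\alpha z$ with $|\alpha|=3$ satisfies
\[
\ii\partial_tZ+\tfrac12\Delta Z=\tilde V_1Z+\tilde V_2\bar Z+O_{H^1}\big(N^C(\|z\|_{H^3}+\|z\|_{H^4}^2)+\mu_n^{1/3}\big).
\]
Interpolation with \eqref{zL2} gives $\|z\|_{H^3}\le\mu_n^{2/5}$. The term $\Im\int\tilde V_2(\nabla\bar Z)^2$ cancels in the derivative of
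\[
\|\nabla Z\|_{L^2}^2+2\Re\int\tilde V_2\bar Z^2 .
\]
That derivative is thus $O(\|z\|_{H^4}^2+N^C\mu_n^{2/3})$. Gronwall's inequality gives $\|z\|_{H^4}\lesssim N^C\mu_n^{1/3}$. For large $B$ this improves the assumption.

\emph{Step 4: the limit.} We have obtained solutions $u^{(n_1)}$ of $\cE(u)=0$ on $[t_{n_0},t_{n_1}]$ with $\|u^{(n_1)}-U\|_{H^4}\le2$. Their masses and energies are bounded, as one sees at time $t_{n_0}$. Their variances are bounded at time $t_{n_1}$. Since $|\frac{\dd}{\dd t}\|xu\|_{L^2}|\le\|\nabla u\|_{L^2}$, they are bounded at all times.

A subsequence converges weakly, and locally uniformly, to a solution $u\in L^\infty_{\rm loc}([t_{n_0},0);H^4)$. By local uniqueness it is the $C_tH^4$ solution with data $u(t_{n_0})$. As $u-U$ is bounded in $L^\infty$, Theorem~\ref{thm:approx}(iii) gives the blow-up rate. A translation in time completes the proof.
\end{proof}

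\appendix

\section{Analysis of the Model System}\label{app:ode}

\begin{proof}[Proof of Lemma \ref{lem:ode}]
After rescaling $\Gamma$ and $D$, we may assume $\beta=1$.

\emph{Step 1: the frozen conversion.} The quantities $|A_0|$, $f_1=c_1|A_1|^2+I$ and $f_2=c_2|A_2|^2+I$ are conserved, and $c_3|A_3|^2=I$. By (C2), $f_1<f_2$. With a suitable sign of $\Theta$, the system reduces to
\[
\dot I=\partial_\Theta E,\qquad\dot\Theta=-\partial_IE,\qquad E=H(I,\Theta)+DI,\qquad H(0,\Theta)=0 .
\]
The phase space is the disc $0<I\le f_1$, in which $I=f_1$ is a single point.

Let $w=\sum_{j\ge1}A_j\ee^{\ii\vartheta_j}$. Averaging first over $\vartheta_0$ gives
\[
(\sigma+1)\cH=\sum_{i\ge0}\binom{\sigma+1}i^2|A_0|^{2\sigma+2-2i}\langle|w|^{2i}\rangle .
\]
The terms with $i\le1$ are affine in $I$. Up to such terms and a positive factor, $H$ equals
\[
\langle|w|^4\rangle=2\Big(\sum_{j\ge1}|A_j|^2\Big)^2-\sum_{j\ge1}|A_j|^4+8\Re(A_1A_2\bar A_3\bar A_4)
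\]
plus an analytic function of $I$ and $I\mathsf g\cos\Theta$ of size $O(1/\rho_0)$. Here $\mathsf g=\sqrt{(f_1-I)(f_2-I)}$, which satisfies $\mathsf g'\le-1$ and $\mathsf g''\le0$. In particular, $H$ increases strictly with $\cos\Theta$.

Its values at $\Theta=0$ and $\Theta=\pi$ have the form $H_\pm=P_1(I)\pm P_2(I)\mathsf g$, with $P_2(0)=0$. Put $a=1/(c_3c_4)$. By (C3), $a$ lies near $[1,1.1]$, and up to small errors
\[
P_1''=2(4a^2-14a+6)\in[-10,-8],\qquad P_2'=8\sqrt a,\qquad P_2''=0 .
\]
Since $(P_2\mathsf g)''\le P_2''\mathsf g-2P_2'$, we obtain
\begin{equation}\label{conv}
H_+''<0<H_-''\qquad\text{uniformly}.
\end{equation}
The point $I=f_1$ is not an equilibrium. So for frozen $D$ the only equilibria with $I>0$ are at most one nondegenerate maximum and one nondegenerate minimum. Every other orbit with $E\neq0$ is periodic.

\emph{Step 2: the frozen deposit.} Here $f_1=|A_1|^2+I$, $|A_2|^2+I$ and $|A_3|^2-I$ are conserved. Remove the phases of $A_2$ and $A_3$. Up to a positive factor, the Hamiltonian is then a Hermitian form in $(A_1,A_4)$, whose off-diagonal entry is bounded away from zero, plus a remainder of fourth order. The bounds are uniform for large $\rho_0$.

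The reduced phase space is a sphere. For small $\rho_*$, the energy $E$ on it is a $C^2$-small perturbation of a nonzero linear function. So there are exactly two equilibria, both nondegenerate centers, and all other orbits are periodic.

\emph{Step 3: large $|D|$.} Since $\dot E=I/\Gamma$, we have $\frac{\dd}{\dd s}(E/D)=-H/(\Gamma D^2)$. Hence $I$ changes by $O(1/D_0)$ on each half-line $|D|\ge D_0$. In a conversion $H=O(I)$, so $I$ changes there by at most a bounded factor. For bounded $D$ we have $|\dot I|\lesssim I$ in a conversion. This proves the first assertion of (a).

Three steps of Hamiltonian averaging over the flow of $I$ give a change of variables $\mathrm{id}+O(1/D)$ that commutes with the phase symmetries. In the new variables
\[
\ii\dot A_j=\Omega_j(|A_0|^2,\dots,|A_4|^2,s)A_j+O(|D|^{-3})
\]
in $C^1$, where $\Omega_j$ is real with bounded derivatives in the $|A_i|^2$. Let $\mathsf x$ be the norm of a variation. Let $\mathsf y$ be the size of the corresponding variation of the $|A_j|^2$. Then
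\[
\dot{\mathsf x}\lesssim\mathsf y+|D|^{-3}\mathsf x,\qquad\dot{\mathsf y}\lesssim|D|^{-3}\mathsf x .
\]
These bounds hold with the weight $\sqrt I$ too, because the equations for $A_3,A_4$ are odd in $(A_3,A_4)$. Apply Gronwall's inequality to $|D|^{-3/2}\mathsf x+\mathsf y$. For any small $\kappa$, this proves the bound in (c) on $|D|\ge\kappa^{-2}$, with the factor $\ee^{C\kappa\Gamma}$.

\emph{Step 4: a criterion.} In a conversion we add the circle $I=0$ to the phase space. The weighted linearized system extends continuously to it. Call a point \emph{good} if the frozen linearized flow along its forward orbit grows at most polynomially.

A good point has a time $s\ge1$ at which this flow has norm less than $\ee^{\kappa s}$. The same is true on a neighborhood, and for the true system when $\Gamma$ is large. Take a finite cover and concatenate. We find that the growth over a time $s$ is at most $C_\kappa\ee^{\kappa s}$, as long as the solution stays near a fixed compact set of good points.

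Centers and periodic orbits of the reduced system are good. Indeed, the linearization is block triangular in the conserved quantities, the reduced variables and the symmetry angles, and a periodic orbit of a planar Hamiltonian system has multipliers $1$. In a deposit the points with $f_1=0$ are good as well, since the system for $(A_1,A_4)$ is Hermitian there. So all points of a deposit are good, and (c) holds for deposits.

\emph{Step 5: the unstable window.} In a conversion,
\[
E=I\,e(\Theta,D)+O(I^2),\qquad e=D+a_0+a_1\cos\Theta,\qquad a_1>0 .
\]
For $D$ in an interval $(D_-,D_+)$, the function $e$ has two simple zeros. At one of them $\Theta$ is attracted and $I$ grows exponentially. At the other $\Theta$ is repelled and $I$ decays. We take $D_*=D_-+\eta_1$ with $\eta_1$ small, and we let $\Theta_*$ be the attracting zero.

Points with $I=0$ at the attracting zero are good, because the weight grows at the top exponent of the system for $(A_3,\bar A_4)$. The solution stays near these points until $I$ reaches a small $\eta_2=\eta_2(\kappa)$, or until $D=D_+-\kappa$.

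Suppose that $I$ reaches $\eta_2$ first. The energy starts exponentially small, and each visit to $I\ge\eta_2$ raises it by $\gtrsim1/\Gamma$. So from then on $I\gtrsim E\gtrsim1/\Gamma$.

Consider an interval of length $s$ on which $I\le\eta_2$ and $D\le D_+-\kappa$. The angle spends a bounded time away from the two zeros, and it can only pass from the repelling one to the attracting one. So $\min I\lesssim\ee^{-s/C}$ on this interval, and hence $s\lesssim\log(2/E)$. It follows that $E$ reaches a level $\eta_3$ within the time
\[
C\sum_{i\le C\eta_3\Gamma}\log(C\Gamma/i)\le C\Gamma\eta_3\log(1/\eta_3),
\]
unless $D$ reaches $D_+-\kappa$ first. For small $\eta_3$ this time is at most $\kappa\Gamma$.

Afterwards $E\ge\eta_3$, and such points are good by Step 1. For $D\ge D_++\kappa$ all points are good: $E>0$ when $I>0$, by \eqref{conv}, and at $I=0$ the system for $(A_3,\bar A_4)$ is elliptic. The intervals not yet covered have total length $O(\kappa\Gamma)$, and on them we use Gronwall's inequality. Since $\kappa$ is arbitrary, (c) follows. Only the closeness of the initial angle to the attracting zero was used, which gives the last sentence of (c).

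\emph{Step 6: efficiency.} We use the classical adiabatic theorem \cite{AKN} in the following form. Let a planar Hamiltonian depend on a parameter that moves at rate $1/\Gamma$. In a compact region filled by closed orbits around a nondegenerate center, the area enclosed by the frozen orbit through the solution changes by $o(1)$ over times $O(\Gamma)$.

In a conversion, take $\kappa_1$ so small that for $y=-\kappa_1\Gamma$ the level $I=\eta_2$ is reached before $D=D_-+2\eta_1$. By Step 5, $E$ is bounded below by a positive constant at $D=D_-+3\eta_1$. By \eqref{conv}, the set $\{E\ge0\}$ has area $O(\eta_1)$ there.

So at $D=D_0$, the superlevel set of $E$ through the solution has area $O(\eta_1)$. This set contains all points where $I$ exceeds its current value by $C/D_0$. Hence $I\ge f_1-C\eta_1-C/D_0$. Together with Step 3, this proves (a).

In a deposit, the superlevel set has area $O(1/D_0)$ at $D=-D_0$. The same argument proves (b) when $f_1\ge\eta/2$, and (b) is trivial otherwise.
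\end{proof}

\section{Construction of Feeders}\label{app:feed}

\begin{proof}[Proof of Lemma \ref{lem:feed}]
By Galilean invariance and translations, it suffices to treat one output line.

\emph{Step 1: a basic feeder.} Take three sources $A,B,C$. The lines emitted by $A$ and $B$ react at $z'$ and produce a velocity $v$. This line reacts at $z$ with the line emitted by $C$, and produces the output velocity $w$.

The lines that $A$ can emit fill a cone. Its conormal is $g_A\cdot(\dd x-v_A\dd t)$, where $g_A$ is the difference $v_3-v_4$ at that source. The vectors $g_A,g_B,g_C$ can be chosen freely.

Let an output line near the given one be prescribed. It meets the cone of $C$ transversally, which determines $z$ and $v_C$. The cones of $A$ and $B$ meet in a surface $Y$. For $z'\in Y$, let $v$ be the velocity of the segment $z'z$. We must solve
\begin{equation}\label{two}
(v-v_A)\cdot(v-v_B)=0,\qquad(w-v)\cdot(w-v_C)=0 .
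\end{equation}
When the segment is short, the variation of $v$ dominates the differentials of these equations. It is proportional to $\dd x-v\,\dd t$, which ranges over the plane orthogonal to
\[
\frac{g_A}{g_A\cdot(v-v_A)}-\frac{g_B}{g_B\cdot(v-v_B)} .
\]
For a generic configuration this vector, $2v-v_A-v_B$ and $w-v_C$ are independent. So the implicit function theorem solves \eqref{two}, also after small displacements of the sources.

Thus $z'\in Y$, together with $v$ and $w$ on their spheres, are local coordinates on the space of output lines. For generic $g_A,g_B,g_C$, each of $v_A,v_B,v_C$ ranges over an open part of its sphere as the output varies.

If only the velocities are considered, \eqref{two} confines $v$ to a circle. The emitted velocities are then free on their spheres, and the circle moves with $v_C$. This was used in Step 6 of Proposition~\ref{prop:net}.

\emph{Step 2: chirps.} At a level reaction put $e=v_3-v_1$ and $f=v_4-v_1$. Eliminating $\psi_4$ shows that \eqref{chirp} is equivalent to
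\[
(v_3-v_4)\cdot\nabla\psi_3=e\cdot\nabla\psi_2-f\cdot\nabla\psi_1\ \text{ on }\Sigma,\qquad\beta=(e\cdot\nabla)(f\cdot\nabla)(\psi_1+\psi_2).
\]
At each source we fix $\psi_1,\psi_2$ so that $\beta>0$ for all nearby emissions. The chirp emitted by $A$ is then free up to polynomials annihilated by $g_A\cdot\nabla$.

At $z'$ we can therefore add to $u_1=f\cdot\nabla\psi_1$ any affine function constant along $g_A$. We can likewise add to $u_2=e\cdot\nabla\psi_2$ any affine function constant along $g_B$. So $u_2-u_1$ is arbitrary.

Adding to both a linear function constant along $g_A$ and $g_B$ leaves $u_2-u_1$ unchanged. It changes $\beta=e\cdot\nabla u_1+f\cdot\nabla u_2$, provided that $g_A$, $g_B$ and $v_B-v_A$ are independent. Hence we obtain any output chirp with $\beta=1$. The same argument applies at $z$. All the conditions used are generic.

\emph{Step 3: general position.} Starting from $l$, add two full levels of level conversions backward in time. Feed each of the four resulting lines by a basic feeder. This gives (a).

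The whole configuration can be perturbed backward, one vertex at a time, with each new velocity ranging over an open set. This gives the general position stated in the lemma. We then fix the sources.

For (b), keep the output fixed. The lines of the two upper levels can be moved off given lines in the same way. Each of the four lines below them ranges over an open set of lines. By Step 1, every line created in a basic feeder then has a velocity that ranges over an open part of a sphere.

The lines through a point that meet a given line, not through that point, have velocities on a straight line. So each given line excludes at most two points of the sphere. We move the emitted lines first, then those born at $z'$, and then those born at $z$. Each condition is open and dense, and there are finitely many of them. This proves (b).
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AKN} V.~I. Arnold, V.~V. Kozlov, A.~I. Neishtadt, \emph{Mathematical Aspects of Classical and Celestial Mechanics}, 3rd ed., Springer, 2006.
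\bibitem{Bo99} J. Bourgain, Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case, \emph{J. Amer. Math. Soc.} 12 (1999).
\bibitem{Bo00} J. Bourgain, Problems in Hamiltonian PDE's, \emph{Geom. Funct. Anal.}, Special Volume (2000).
\bibitem{BCGS} K. Buck, A. Carballeira, J. G\'omez-Serrano, J. Shi, Blow-up for energy supercritical defocusing nonlinear Schr\"odinger equations in dimensions three, four and five, arXiv:2609.23685.
\bibitem{CIP} M. Cadiot, A.~D. Ionescu, S. Palasek, Finite-time blow-up for the real-valued defocusing energy-supercritical NLW, arXiv:2610.06678.
\bibitem{CGSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi, G. Staffilani, Non-radial implosion for the defocusing nonlinear Schr\"odinger equation in $\mathbb T^d$ and $\RR^d$, arXiv:2410.04532.
\bibitem{CDS} R. Carles, E. Dumas, C. Sparber, Multiphase weakly nonlinear geometric optics for Schr\"odinger equations, \emph{SIAM J. Math. Anal.} 42 (2010).
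\bibitem{CN} T. Cazenave, I. Naumkin, Modified scattering for the critical nonlinear Schr\"odinger equation, \emph{J. Funct. Anal.} 274 (2018).
\bibitem{CKSTT08} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\RR^3$, \emph{Ann. of Math.} 167 (2008).
\bibitem{CKSTT10} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation, \emph{Invent. Math.} 181 (2010).
\bibitem{CMZ} D. C\'ordoba, L. Mart\'inez-Zoroa, Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force, arXiv:2309.08495.
\bibitem{GV} J. Ginibre, G. Velo, On a class of nonlinear Schr\"odinger equations. I, \emph{J. Funct. Anal.} 32 (1979).
\bibitem{JMR} J.-L. Joly, G. M\'etivier, J. Rauch, Coherent and focusing multidimensional nonlinear geometric optics, \emph{Ann. Sci. \'Ecole Norm. Sup.} 28 (1995).
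\bibitem{KM} E. Khain, B. Meerson, Parametric autoresonance, \emph{Phys. Rev. E} 64 (2001).
\bibitem{KV} R. Killip, M. Visan, Energy-supercritical NLS: critical $\dot H^s$-bounds imply scattering, \emph{Comm. Partial Differential Equations} 35 (2010).
\bibitem{KG} O.~M. Kiselev, S.~G. Glebov, The capture into parametric autoresonance, \emph{Nonlinear Dynam.} 48 (2007).
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations, \emph{Invent. Math.} 227 (2022).
\bibitem{Nash} J. Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.} 60 (1954).
\bibitem{OAI} OpenAI, Stable self-similar blowup for a supercritical defocusing Schr\"odinger equation on the torus, preprint (2026), github.com/openai/math.
\bibitem{PTV} F. Planchon, N. Tzvetkov, N. Visciglia, On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds, \emph{Anal. PDE} 10 (2017).
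\bibitem{Ro} M.~N. Rosenbluth, Parametric instabilities in inhomogeneous media, \emph{Phys. Rev. Lett.} 29 (1972).
\bibitem{SWZ} F. Shao, D. Wei, Z. Zhang, On blow-up for the supercritical defocusing nonlinear scalar wave equation, arXiv:2610.19757.
\bibitem{Tao} T. Tao, Finite time blowup for a supercritical defocusing nonlinear Schr\"odinger system, \emph{Anal. PDE} 11 (2018).
\end{thebibliography}

\end{document}
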